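\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\PA}{\mathrm{PA}}
\newcommand{\HA}{\mathrm{HA}}
\newcommand{\HAS}{\mathrm{HAS}}
\newcommand{\IZF}{\mathrm{IZF}}
\newcommand{\iGL}{\mathrm{iGL}}
\newcommand{\iSL}{\mathrm{iSL}}
\newcommand{\C}{\mathsf C}
\newcommand{\M}{\mathcal M}
\newcommand{\HH}{\mathbb H}
\newcommand{\st}{\mathrm{st}}

\title{Provability logics of intuitionistic set theory,\\
second-order arithmetic and the theory $\HA^*$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Solovay's theorem assigns one and the same provability logic to Peano
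arithmetic, to second-order arithmetic and to $\mathrm{ZF}$. Its
intuitionistic counterpart was proved by Mojtahedi for Heyting arithmetic
$\HA$. We determine the provability logics of three further intuitionistic
theories: second-order arithmetic $\HAS$, the set theory $\IZF$ (assumed
$\Sigma_1$-sound), and Visser's theory $\HA^*$, in which every sentence
implies its own provability. The first two coincide with the provability
logic of $\HA$. The third is obtained from it by adding the completeness
principle and weakening one scheme. We give sound and complete calculi and
prove that they are decidable. The proof treats principles of provability
as transformations of proofs. It needs only two properties of the
underlying theory: the label of a provable disjunction is computed by
Kleene realizability, and the theory is closed under a gluing translation.
\end{abstract}

\tableofcontents

\section{Introduction}

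The provability logic of a theory $T$ consists of the modal formulas that
$T$ proves under every substitution of sentences for variables, with $\Box$
read as provability in $T$. Solovay~\cite{Sol76} showed that for Peano
arithmetic $\PA$ this logic is $\mathrm{GL}$. The answer stays the same for
second-order arithmetic and for $\mathrm{ZF}$, provided these theories are
$\Sigma_1$-sound. Over intuitionistic logic there is no such stability, and
a theory may lose principles of provability when axioms are added to it.
For Heyting arithmetic $\HA$ the problem remained open for about fifty
years, until Mojtahedi~\cite{Moj22} axiomatized its provability logic and
proved it decidable.

This leaves two natural questions. The first concerns the stronger systems
of intuitionistic mathematics, second-order arithmetic $\HAS$ and the set
theory $\IZF$ (with Collection). To our knowledge, the provability logic of
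neither has been determined. The second concerns the theory $\HA^*$,
introduced by Visser~\cite{Vis82} in 1982, which extends $\HA$ by the
completeness principle $A\to\Box A$ for its own provability predicate. Its
provability logic is known to be stronger than the obvious candidate, the
strong L\"ob logic $\iSL$ (see~\cite{VL24}), but it has been described only
for substitutions of $\Sigma_1$-sentences~\cite{AM19}.

We answer both questions. In \S\ref{sec:calc} we define two calculi, $\C$
and $\C^*$, and prove the following.

\begin{theorem}\label{th:main}
\begin{enumerate}[label=\textup{(\arabic*)},itemsep=1pt]
\item The provability logic of every $\Sigma_1$-sound regular theory
\textup{(Definition~\ref{def:reg})} is the set of theorems of $\C$. The
theories $\HA$, $\HAS$ and $\IZF$ are regular.
\item The provability logic of $\HA^*$ is the set of theorems of $\C^*$.
\item Both sets are decidable, and belong to $\mathrm{coNEXPTIME}$.
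\end{enumerate}
\end{theorem}

The approach has a parallel in the logic of problems and propositions of
Onoprienko and Vereshchagin~\cite{OV26}. There proofs are the solutions of
a problem in the sense of Kleene, and a principle of provability is a
transformation of proofs. A solution of a disjunction carries a computed
label, and co-reflection (``from a solution, construct a proof that there
is one'') holds for the problems of the class $\Sigma$. We apply two similar
facts to proofs in an intuitionistic theory. From a proof of a disjunction
one extracts a program for its label. The statement that the program
outputs a given label is a $\Sigma_1$-sentence, so it co-reflects and can be
handled classically. All communication between the theory and its
classical metatheory will pass through such sentences. The disjuncts
themselves remain black boxes, and this is why they may speak about sets.

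\paragraph{The place of the results.} For $T=\HA$,
Theorem~\ref{th:main}(1) is Mojtahedi's theorem in a different
axiomatization, and we claim no novelty for it. His proof rests on the
$\Sigma_1$-provability logic of $\HA$~\cite{AM18}, whose completeness proof
builds first-order Kripke models of $\HA$. Ours uses neither result and
builds no such models. The sources of its separate steps are listed in
\S\ref{sec:comp}. The predicative set theory $\mathrm{CZF}$ is not covered.

After the preliminaries (\S\ref{sec:lang}, \S\ref{sec:prelim}) we define
validity and verify the main scheme (\S\ref{sec:valid}). The calculi, their
soundness and their completeness occupy \S\ref{sec:calc}. Related results
and open questions are discussed in \S\ref{sec:comp} and \S\ref{sec:open}.
Two constructions are deferred to the appendix.

\section{Language and notation}\label{sec:lang}

Modal formulas are built from variables and $\bot$ by $\wedge$, $\vee$,
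$\to$ and $\Box$. We put $\neg A:=A\to\bot$ and $\top:=\neg\bot$. The empty
conjunction is $\top$ and the empty disjunction is $\bot$. A formula of the
form $\Box A$ is \emph{boxed}. A \emph{sequent} is an expression $A\rhd B$,
where $A$ and $B$ are modal formulas.

The logic $\iGL$ extends intuitionistic propositional logic by the schemes
$\Box(A\to B)\to(\Box A\to\Box B)$ and $\Box(\Box A\to A)\to\Box A$ and the
necessitation rule. The logic $\iSL$ is $\iGL$ plus the scheme
$A\to\Box A$.

\begin{definition}[candidates]\label{def:cand}
Let $X=\bigwedge_i(B_i\to C_i)$, and let $\vec D$ be a finite list of
formulas. For each formula $F$ among the $B_i$ and the $D_j$, the
\emph{candidate} $\{X\}F$ is $F$ if $F$ is boxed, and $X\to F$ otherwise.
The disjunction of all the candidates is denoted by $V(X,\vec D)$.
\end{definition}

\section{Arithmetical preliminaries}\label{sec:prelim}

The language of $\HA$ and $\PA$ has symbols for all primitive recursive
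functions. A statement about formulas and proofs holds \emph{verifiably} if
$\PA$ proves it. A \emph{theory} is a primitive recursively axiomatized
theory over intuitionistic logic that verifiably contains $\HA$; in set
theory the numbers are the elements of $\omega$. We write $\Box$ also for
the standard provability predicate of the theory under discussion.

A \emph{$\Sigma$-sentence} is a sentence $\exists n\,f(n)=0$. The letter
$S$ always denotes a $\Sigma$-sentence. Up to equivalence in $\HA$, these
sentences include all $\Box A$ and are closed under $\wedge$ and $\vee$.
They satisfy \emph{co-reflection}: verifiably, $\HA\vdash S\to\Box S$.

\subsection{The classical companion}

For a theory $T$, let $T^c$ be $\PA$ together with all implications
$S\to S'$ provable in $T$. We axiomatize it primitive recursively by
Craig's trick. Let $T^c_m$ be its fragment with axioms of number at most
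$m$, and let $\Box^c$, $\Box^c_m$ be the corresponding provability
predicates. Like every extension of $\PA$ in the same language, $T^c$
verifiably proves \emph{reflection} $\Box^c_mA\to A$ for all $m$ and all
sentences $A$ (see~\cite{HP93}).

\begin{lemma}[transfer]\label{lem:transfer}
Verifiably, $T^c\vdash S\to S'$ if and only if $T\vdash S\to S'$, and
$\PA\vdash S\to S'$ if and only if $\HA\vdash S\to S'$. If $T$ is
$\Sigma_1$-sound, all theorems of $T^c$ are true.
\end{lemma}

\begin{proof}
Use the negative translation with $S'$ in place of falsity~\cite{Fri78}. It
turns the theorems of $\PA$ into theorems of $\HA$, and a $\Sigma$-sentence
$S_1$ into an equivalent of $(S_1\to S')\to S'$. Hence an axiom
$S_1\to S_2$ implies its own translation, and the translation of $S\to S'$
implies $S\to S'$. This gives the two equivalences. If $T\vdash S_1\to S_2$
and $S_1$ is true, then $T\vdash S_2$. So for a $\Sigma_1$-sound $T$ all
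axioms of $T^c$ are true.
\end{proof}

\subsection{Regular theories}

\begin{definition}[regular theory]\label{def:reg}
A theory $T$ is \emph{regular} if it verifiably has the following two
properties, where $A$, $B$, $A_i$, $X$, $Z$ range over its sentences.
\begin{enumerate}[leftmargin=2.4em,itemsep=2pt]
\item[(D)] \emph{Labels.} If $T\vdash S\to\bigvee_{i=1}^mA_i$, then there
are $\Sigma$-sentences $S_1,\dots,S_m$ such that
$T\vdash S\to\bigvee_iS_i$ and $T\vdash S_i\to A_i$ for all $i$.
\item[(G)] \emph{Gluing.} There is a translation $A\mapsto A^\circ$,
primitive recursive in $A$ and in the parameters $X$, $Z$, such that
$T\vdash A$ implies $T\vdash A^\circ$, and $T$ proves
\begin{gather*}
Z\to A^\circ,\qquad A^\circ\to[A],\qquad
\bot^\circ\leftrightarrow Z,\qquad S^\circ\leftrightarrow S\vee Z,\\
(A\wedge B)^\circ\leftrightarrow A^\circ\wedge B^\circ,\qquad
(A\vee B)^\circ\leftrightarrow A^\circ\vee B^\circ,\\
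(A\to B)^\circ\leftrightarrow(A^\circ\to B^\circ)\wedge[A\to B].
\end{gather*}
Here $[A]$ abbreviates $(X\to A)\vee Z$.
\end{enumerate}
\end{definition}

Informally, $A^\circ$ says that $A$ holds at a new root placed under the
part of the universe where $X$ holds. At this root $Z$ plays the role of
falsity.

\begin{proposition}\label{prop:reg}
The theories $\HA$, $\HAS$ and $\IZF$ are regular.
\end{proposition}

\begin{proof}
All three are closed under \emph{Church's rule}: if
$T\vdash\forall n\,\exists k\,A(n,k)$, where $A$ is any formula with no
other free variables, then for some index $e$
\[
T\vdash\forall n\,\exists k\,\bigl(\{e\}(n)\simeq k\wedge A(n,k)\bigr).
\]
See~\cite{Tro98} for $\HA$ and $\HAS$, and~\cite{Rat08} for $\IZF$. These
proofs use Kleene realizability combined with truth. They build a realizing
term and a new derivation by primitive recursion on the given derivation.
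For $e$ one takes a program that evaluates this term on $n$, so the term is
never evaluated in the metatheory. Thus the closure is verifiable.

Let $S$ be $\exists n\,f(n)=0$, and let $T\vdash S\to\bigvee_iA_i$. Since
equality of numbers is decidable,
\[
T\vdash\forall n\,\exists k\,\Bigl((k=0\wedge f(n)\ne0)\vee
\bigvee_{i=1}^m(k=i\wedge A_i)\Bigr).
\]
Take $e$ by Church's rule and put $S_i:=\exists n\,\{e\}(n)\simeq i$. This
proves (D). Property (G) is proved in the appendix.
\end{proof}

\subsection{The theory $\HA^*$}

Let $\Box$ be provability in $\HA$, with free variables entering as
numerals. The translation $A\mapsto A^g$ preserves atomic formulas and
commutes with $\wedge$, $\vee$, $\exists$, and
\[
(A\to B)^g:=(A^g\to B^g)\wedge\Box(A^g\to B^g),\qquad
(\forall n\,A)^g:=\forall n\,A^g\wedge\Box\forall n\,A^g.
\]
By definition $\HA^*\vdash A$ means $\HA\vdash A^g$, and the provability
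predicate of $\HA^*$ is $\Box^*A:=\Box A^g$. Visser~\cite{Vis82} proved
that $\HA^*$ verifiably contains $\HA$ and is closed under intuitionistic
logic, and that it proves $A\to\Box^*A$ for all $A$. Since $S^g=S$, we
verifiably have
\begin{equation}\label{eq:star}
\HA^*\vdash S\to A\quad\Longleftrightarrow\quad\HA\vdash S\to A^g.
\end{equation}
In particular, property (D) passes from $\HA$ to $\HA^*$.

\begin{remark}[metatheoretic assumptions]
The theories $\HA$ and $\HAS$ are $\Sigma_1$-sound, because they are true in
the standard model. For $\IZF$ this is an assumption, as it is for
$\mathrm{ZF}$ in Solovay's theorem. It is used only for completeness.
(End of remark.)
\end{remark}

\section{Validity}\label{sec:valid}

Let $T$ be a theory or $\HA^*$. A \emph{realization} $\sigma$ assigns a
sentence of $T$ to each variable. It extends to all modal formulas by
preserving the connectives and reading $\Box$ as provability in $T$. We
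write $A^\sigma$ for the result.

\begin{definition}[validity]\label{def:valid}
A formula $A$ is \emph{valid} in $T$ if $T\vdash A^\sigma$ for every
$\sigma$. A sequent $A\rhd B$ is \emph{valid} in $T$ if, for every
$\sigma$, $\PA$ proves:
\begin{center}
for every $\Sigma$-sentence $S$, if $T\vdash S\to A^\sigma$, then
$T\vdash S\to B^\sigma$.
\end{center}
\end{definition}

The provability logic of $T$ is the set of valid formulas. A valid sequent
is a transformation of proofs, namely Visser's
$\Sigma_1$-preservativity~\cite{Vis02}. If $\top\rhd A$ is valid, then so
is $A$: take a true $S$ and use the soundness of $\PA$.

\begin{lemma}[Visser's scheme]\label{lem:visser}
Let $X$ and $\vec D$ be as in Definition~\ref{def:cand}.
\begin{enumerate}[label=\textup{(\arabic*)},itemsep=1pt]
\item The sequent $(X\to\bigvee\vec D)\rhd V(X,\vec D)$ is valid in every
regular theory.
\item The sequent $\Box X\wedge(X\to\bigvee\vec D)\rhd V(X,\vec D)$ is
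valid in $\HA^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
We omit $\sigma$ and argue in $\PA$.

(1) Apply (G) with the parameters $X$ and $Z:=V(X,\vec D)$. For each $F$
among the $B_i$ and $D_j$, the theory proves $F^\circ\to Z$. Indeed, if $F$
is boxed then $F^\circ\leftrightarrow F\vee Z$, and otherwise
$F^\circ\to(X\to F)\vee Z$. In particular it proves
$B_i^\circ\to Z$, and hence $B_i^\circ\to C_i^\circ$. It also proves
$[B_i\to C_i]$, so it proves $X^\circ$. Now a proof of
$S\to(X\to\bigvee\vec D)$ gives a proof of
$S^\circ\to(X^\circ\to\bigvee_jD_j^\circ)$, and therefore of $S\to Z$.

(2) Put $X':=\bigwedge_i(B_i^g\to C_i^g)$, so that
$\HA\vdash X^g\leftrightarrow X'\wedge\Box X'$. Suppose that $\HA^*$ proves
$S\to\Box^*X\wedge(X\to\bigvee\vec D)$. By~\eqref{eq:star}, $\HA$ proves
$S\to\Box X'$ and $S\to(X^g\to\bigvee_jD_j^g)$. Hence it proves
$S\to(X'\to\bigvee_jD_j^g)$.

The argument of (1), followed by (D), gives $\Sigma$-sentences $S_F$ with
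$\HA\vdash S\to\bigvee_FS_F$. Here $\HA\vdash S_F\to F^g$ if $F$ is boxed,
and $\HA\vdash S_F\to(X'\to F^g)$ otherwise. In the second case $\HA$
proves $S_F\to(X^g\to F^g)$, and by co-reflection also
$S_F\to\Box(X^g\to F^g)$. Thus $\HA\vdash S_F\to(\{X\}F)^g$ in both cases,
and~\eqref{eq:star} completes the proof.
\end{proof}

\section{Calculi}\label{sec:calc}

\subsection{The calculi $\C$ and $\C^*$}

\begin{definition}[the system $\C$]
The axioms are the sequents
\[
\begin{array}{ll}
\text{(A1)}&A\rhd B,\quad\text{if }\iGL\vdash A\to B;\\[2pt]
\text{(A2)}&A\rhd\Box A;\\[2pt]
\text{(A3)}&(X\to\bigvee\vec D)\rhd V(X,\vec D),\quad
\text{where $X$ is a conjunction of implications.}
\end{array}
\]
The rules are
\begin{gather*}
\text{(Tr)}\ \frac{A\rhd B\quad B\rhd C}{A\rhd C},\qquad
\text{(Conj)}\ \frac{A\rhd B\quad A\rhd C}{A\rhd B\wedge C},\qquad
\text{(Disj)}\ \frac{A\rhd C\quad B\rhd C}{A\vee B\rhd C},\\[4pt]
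\text{(Mont)}\ \frac{A\wedge\Box C\rhd B}{A\rhd(\Box C\to B)},\qquad
\text{(Box)}\ \frac{A\rhd B}{\top\rhd(\Box A\to\Box B)}.
\end{gather*}
A formula $A$ is a \emph{theorem} if $\top\rhd A$ is derivable.
\end{definition}

\begin{definition}[the system $\C^*$]
In (A1) replace $\iGL$ by $\iSL$, and replace (A3) by
\[
\text{(A3$^*$)}\qquad\Box X\wedge(X\to\textstyle\bigvee\vec D)\rhd
V(X,\vec D).
\]
Everything else is unchanged.
\end{definition}

\begin{example}
(1) In both calculi (A1), (A2), (Tr) and (Disj) give
$A\vee B\rhd A\vee\Box B$. The rule (Box) then gives Leivant's principle
$\Box(A\vee B)\to\Box(A\vee\Box B)$.

(2) In $\C$, the axiom (A3) with $X=\neg\Box A$ and the empty list $\vec D$
is $\neg\neg\Box A\rhd\Box A$. This gives the formalized Markov rule
$\Box\neg\neg\Box A\to\Box\Box A$.

(3) In $\C^*$, apply (A3$^*$) with $X=\neg p$ and $\vec D=q_1,q_2$. The
candidate $\neg p\to p$ implies $\neg p\to q_1$. So (Mont) and (Box) give
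the theorem
\[
\Box(\neg p\to q_1\vee q_2)\to
\Box\bigl(\Box\neg p\to(\neg p\to q_1)\vee(\neg p\to q_2)\bigr).
\]
\end{example}

\subsection{Soundness}

\begin{theorem}[soundness]\label{th:sound}
Every sequent derivable in $\C$ is valid in every regular theory. Every
sequent derivable in $\C^*$ is valid in $\HA^*$.
\end{theorem}

\begin{proof}
We use induction on the derivation and omit $\sigma$. The theorems of
$\iGL$ are valid in every theory, and those of $\iSL$ are valid in $\HA^*$.
This gives (A1). For (A2), a proof of $S\to A$ yields a proof of
$\Box S\to\Box A$, and we apply co-reflection. The axioms (A3) and (A3$^*$)
are Lemma~\ref{lem:visser}.

The rules (Tr) and (Conj) are immediate. For (Disj), let
$T\vdash S\to A\vee B$, and take $S_1$, $S_2$ by (D). The premises give
$T\vdash S_1\to C$ and $T\vdash S_2\to C$, hence $T\vdash S\to C$. For
(Mont), apply the premise to the $\Sigma$-sentence $S\wedge\Box C$. For
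(Box), the premise with a true $S$ gives $\PA\vdash\Box A\to\Box B$. By
Lemma~\ref{lem:transfer} this implication is provable in $\HA$, hence in
$T$.
\end{proof}

Completeness takes three steps. From a non-theorem we extract a finite
object, called a chart (\S\ref{sec:charts}). The chart gives a substitution
instance that fails in a certain Kripke model (\S\ref{sec:subst}). This
model is then realized in arithmetic (\S\ref{sec:arith}). The two calculi
are treated together, and we speak of the \emph{plain} and the
\emph{starred} case.

\subsection{Finite charts}\label{sec:charts}

A \emph{state tree} is a finite tree $(W,\le)$ with root $r$ whose edges are
of two kinds, \emph{ordinary} and \emph{strict}. Its elements are called
\emph{states}. We write $xRz$ if $x<z$ and the path from $x$ to $z$
contains a strict edge. Note that $x'\le x$, $xRz$ and $z\le z'$ imply
$x'Rz'$.

Fix a formula $\varphi$, and let $\Phi$ be the set of its subformulas. An
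empty intersection of subsets of $\Phi$ is understood to be $\Phi$. A
\emph{type} is a set $t\subseteq\Phi$ that omits $\bot$ and is closed under
modus ponens, and that contains a conjunction (a disjunction) from $\Phi$
exactly when it contains both (at least one) of its members. A type $t$
\emph{fits under} a set $u\subseteq\Phi$ if $t\subseteq u$ and, for every
implication $B\to C$ in $\Phi$,
\[
(B\to C)\in t\quad\Longleftrightarrow\quad
(B\to C)\in u\ \text{ and }\ (B\notin t\text{ or }C\in t).
\]
Every type fits under itself.

\begin{definition}[chart]\label{def:chart}
A \emph{chart} consists of a state tree $W$ and, for each state $x$, a set
$G_x$ of types with a distinguished element $t_x$. Put
$\pi_x:=\bigcap\{t_z:xRz\}$. Put $o_x:=\Phi$ in the plain case and
$o_x:=\pi_x$ in the starred case. We require:
\begin{enumerate}[label=(\alph*),itemsep=1pt]
\item if $xRz$, then every type in $G_z$ contains $\pi_x$; if $t\in G_x$
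and $\Box B\in\Phi$, then $\Box B\in t$ exactly when $B\in\pi_x$;
\item for every $U\subseteq\bigcup_{z\ge x}G_z$, some type in $G_x$ fits
under $o_x\cap\bigcap U$;
\item $t_x$ fits under
$o_x\cap\bigcap\{t_z:\text{an ordinary edge leads from $x$ to $z$}\}$.
\end{enumerate}
The chart \emph{refutes} $\varphi$ if $\varphi\notin t_r$.
\end{definition}

A \emph{filter} is a set of modal formulas that contains all theorems of
the calculus and is closed under modus ponens. It is \emph{prime} if it
omits $\bot$ and contains a member of each disjunction that it contains. It
is \emph{closed} if, together with $A$, it contains every $B$ for which
$A\rhd B$ is derivable. The set of theorems is a closed filter.

\begin{lemma}\label{lem:core}
Let $\Gamma\subseteq w$, where $\Gamma$ is a closed filter and $w$ is a
prime filter. Then there is a closed prime filter $\Delta$ with
$\Gamma\subseteq\Delta\subseteq w$ that contains all boxed formulas of $w$.
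\end{lemma}

\begin{proof}
Take a maximal closed filter $\Delta$ between $\Gamma$ and $w$. For
$Y\notin\Delta$, the formulas $Z$ such that $D\wedge Y\rhd Z$ is derivable
for some $D\in\Delta$ form a larger closed filter. Hence $D\wedge Y\rhd Z$
is derivable for some $D\in\Delta$ and $Z\notin w$.

Suppose that $Y_1\vee Y_2\in\Delta$ and $Y_1,Y_2\notin\Delta$. As $w$ is
prime, the same $D$ and $Z$ can be chosen for $Y_1$ and $Y_2$. Then (Disj)
gives $D\wedge(Y_1\vee Y_2)\rhd Z$, so $Z\in\Delta$, a contradiction.
Suppose that $Y\in w\setminus\Delta$ is boxed. Then (Mont) gives
$(Y\to Z)\in\Delta$, so $Z\in w$, again a contradiction.
\end{proof}

\begin{lemma}[a new root]\label{lem:root}
Let $\Delta$ be a closed prime filter and let $u\supseteq\Delta$ be a
filter, possibly containing $\bot$. In the starred case assume also that
$\Box A\in\Delta$ for all $A\in u$. Then there is a prime filter
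$w\supseteq\Delta$, with the same boxed formulas as $\Delta$, such that
$w\cap\Phi$ fits under $u\cap\Phi$.
\end{lemma}

\begin{proof}
Let $J$ consist of the formulas outside $u$ and the boxed formulas outside
$\Delta$. Put $\mathcal X:=\{D\to E:D\in J,\ E\in u\}$; this is a subset of
$u$.

We claim that the filter generated by $\Delta\cup\mathcal X$ contains no
disjunction of members of $J$, including the empty one. Otherwise
$(X\to\bigvee\vec D)\in\Delta$, where $X$ is a conjunction of members of
$\mathcal X$ and all $D_j$ lie in $J$. We have $X\in u$, so in the starred
case $\Box X\in\Delta$. By (A3) or (A3$^*$) and primeness, $\Delta$
contains a candidate $\{X\}F$ with $F\in J$. If $F$ is boxed, this gives
$F\in\Delta\subseteq u$, contrary to $F\in J$. Otherwise $X\to F$ and $X$
lie in $u$, so $F\in u$, again contrary to $F\in J$.

Let $w$ be a maximal filter containing $\Delta\cup\mathcal X$ and no
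disjunction of members of $J$. It is prime, it is contained in $u$, and it
has the same boxed formulas as $\Delta$. It remains to show that
$(B\to C)\in u$ and $B\notin w$ imply $(B\to C)\in w$. By maximality,
$(B\to\bigvee_jD_j)\in w$ for some $D_j\in J$. Each formula
$D_j\to(B\to C)$ lies in $\mathcal X$. Hence $w$ contains $B\to(B\to C)$,
and so it contains $B\to C$.
\end{proof}

\begin{proposition}\label{prop:chart}
If $\varphi$ is not a theorem of the calculus, then it is refuted by a
chart of depth less than $(N+1)^2$ and branching at most $2N$, where
$N=|\Phi|$.
\end{proposition}

\begin{proof}
We attach to each state $x$ a prime filter $w_x$ and a closed prime filter
$\Delta_x\subseteq w_x$ with the same boxed formulas. Put
$\Gamma_x:=\{A:\Box A\in w_x\}$. This is a closed filter, by the
distribution scheme, (A2) and (Box). It contains $\Delta_x$, by (A2).

At the root take a prime filter $w_r$ omitting $\varphi$, and obtain
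$\Delta_r$ from Lemma~\ref{lem:core} with the set of theorems as $\Gamma$.
A state $x$ gets the following children.
\begin{itemize}[itemsep=2pt]
\item For each $(B\to C)\in\Phi\setminus w_x$ with $B\notin w_x$, an
ordinary edge leads to a state $z$ with $w_z\supseteq w_x\cup\{B\}$ and
$C\notin w_z$. We choose $\Delta_z\supseteq\Delta_x$ by
Lemma~\ref{lem:core}.
\item For each $A\in\Phi\setminus\Gamma_x$, a strict edge leads to a state
$z$ with $w_z\supseteq\Gamma_x\cup\{\Box A\}$ and $A\notin w_z$. Such a
prime filter exists because $(\Box A\to A)\notin\Gamma_x$ by L\"ob's
scheme. We choose $\Delta_z\supseteq\Gamma_x$ by Lemma~\ref{lem:core}.
\end{itemize}
The filters $\Delta_x$, and hence the filters $\Gamma_x$, grow along the
edges. It follows that $xRz$ implies $\Gamma_x\subseteq\Delta_z$. A strict
edge strictly increases $\Gamma_x\cap\Phi$, and an ordinary edge strictly
increases $w_x\cap\Phi$. This gives the bound on the depth.

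Put $t_x:=w_x\cap\Phi$. Let $G_x$ consist of the sets $w\cap\Phi$, where
$w$ is a prime filter that contains $\Delta_x$ and has the same boxed
formulas. If $xRz$, every type in $G_z$ contains $\Gamma_x\cap\Phi$, and
each other formula of $\Phi$ is omitted at a strict child of $x$. Hence
$\pi_x=\Gamma_x\cap\Phi$, and (a) holds.

For (b), choose for each type in $U$ a prime filter that gives it. All
these filters contain $\Delta_x$. Let $u$ be their intersection (the set of
all formulas if $U$ is empty), intersected also with $\Gamma_x$ in the
starred case. Then $u\cap\Phi=o_x\cap\bigcap U$, and Lemma~\ref{lem:root}
applies.

Condition (c) follows from the choice of the ordinary children. In the
starred case we also need $t_x\subseteq\pi_x$, which holds by the scheme
$A\to\Box A$.
\end{proof}

\subsection{From a chart to a substitution}\label{sec:subst}

Let $W$ be a state tree, and introduce a variable $s_x$ for each state.
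Consider the finite partially ordered sets with a monotone map $\st$ into
$W$. Let $(\M,\le)$ be their disjoint union, with one copy of each up to
isomorphism. For a node $k$ put
\[
k\Vdash s_x\iff x\le\st(k),\qquad
k\Vdash\Box\psi\iff k'\Vdash\psi\text{ whenever }\st(k)\mathrel R\st(k').
\]
The connectives are interpreted by Kripke's clauses for the order $\le$.
The model $\M^*$ is defined in the same way, with the larger order
\[
k\preceq k'\quad\Longleftrightarrow\quad
k\le k'\ \text{ or }\ \st(k)\mathrel R\st(k').
\]
Both orders are conversely well-founded, since the components of $\M$ are
finite and every step along $R$ raises the state. Forcing is monotone in
both models.

\begin{proposition}\label{prop:subst}
Let a chart with the tree $W$ refute $\varphi$. Then there is a
substitution $\theta$ of $\Box$-free formulas in the variables $s_x$ such
that $\theta\varphi$ fails at some node of $\M$ \textup{(}of $\M^*$ in the
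starred case\textup{)}.
\end{proposition}

\begin{proof}
Let $\sqsubseteq$ be the order of the model in question.

\emph{Step 1: labels.} A \emph{label} is a pair $(x,t)$ with $t\in G_x$.
Labels are ordered componentwise. For a state $x$ and a set $U$ of labels
with states $\ge x$, define a label $\nu(x,U)$ as follows.
\begin{itemize}[itemsep=1pt]
\item If $U$ has a least element and its state is $x$, then $\nu(x,U)$ is
this element.
\item Otherwise $\nu(x,U)=(x,t)$, where $t\in G_x$ fits under the
intersection of $o_x$ with the types occurring in $U$. Such a type exists
by (b). We take $t=t_x$ whenever $t_x$ fits.
\end{itemize}
By recursion put
\[
U(k):=\{\lambda(k'):k\sqsubset k'\},\qquad\lambda(k):=\nu(\st(k),U(k)).
\]
The map $\lambda$ is monotone. Let $\tau(k)$ be the type in $\lambda(k)$.

One component of $\M$ is a copy $\{k_x\}$ of $W$, with $\st(k_x)=x$, in
which $k_x\le k_z$ means that $z$ is reached from $x$ by ordinary edges. We
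show by downward induction on $x$ that $\tau(k_x)=t_x$. No proper successor
of $k_x$ has the state $x$. The types of the nodes $k_z>k_x$ are the $t_z$,
and by (c) they grow along ordinary edges. The additional successors in the
starred case have types containing $o_x$, by (a). So the intersection in
the definition of $\nu$ is the one in (c), and $t_x$ is chosen.

It follows that, for every node $k$,
\begin{equation}\label{eq:fit}
\tau(k)\text{ fits under }\textstyle\bigcap\{\tau(k'):k\sqsubset k'\}.
\end{equation}
In the first clause for $\nu$ this intersection is $\tau(k)$ itself. In the
second clause it is already contained in $o_x$, where $x=\st(k)$: in the
starred case $k\sqsubset k_z$ whenever $xRz$.

\emph{Step 2: labels are definable.} For each label $a$ we construct a
$\Box$-free formula $P_a$ such that $k\Vdash P_a$ exactly when
$\lambda(k)\ge a$. We use downward induction on $a=(x,t)$. For $b>a$ put
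$N_b:=P_b\to\bigvee_{c>b}P_c$. This formula is forced at $k$ exactly when
no node $k'\sqsupseteq k$ has the label $b$. Put $Q:=\bigvee_{b>a}P_b$, and
for $U\subseteq\{b:b>a\}$ put
\[
\alpha_U:=\bigwedge_{b>a,\ b\notin U}N_b\ \wedge\
\bigwedge_{b\in U}(N_b\to Q).
\]
Call a node \emph{critical} if it does not force $Q$ but all its proper
successors do. Let $k$ be critical. Then $U(k)\subseteq\{b:b>a\}$, and for
$b>a$ the node $k$ forces $N_b$ exactly when $b\notin U(k)$. It forces
$N_b\to Q$ exactly when it does not force $N_b$. Hence $k\Vdash\alpha_U$ if
and only if $U=U(k)$. Now define
\[
P_a:=s_x\ \wedge\ \Bigl(\bigvee_{y>x}s_y\to Q\Bigr)\ \wedge
\bigwedge_{U:\ \nu(x,U)\ne a}(\alpha_U\to Q).
\]

Suppose $\lambda(k)\ge a$. Every node $k'\sqsupseteq k$ that does not force
$Q$ has the label $a$. This gives the second conjunct, and the first is
clear. If such a node forces $\alpha_U$, then so does a critical node $k''$
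above it. Then $U=U(k'')$ and $\nu(x,U)=\lambda(k'')=a$. This gives the
last conjunct.

Conversely, suppose $k\Vdash P_a$. We prove $\lambda(k')\ge a$ by downward
induction on $k'\sqsupseteq k$. If $k'\Vdash Q$, this is clear. Otherwise
$\st(k')=x$. If $k'$ is critical, it forces $\alpha_{U(k')}$, so
$\nu(x,U(k'))=a$. If it is not, then by the induction hypothesis $a$ is the
least element of $U(k')$, and again $\lambda(k')=a$.

\emph{Step 3: the substitution.} Let $\theta p$ be the disjunction of the
formulas $P_{(x,t)}$ with $p\in t$. We show by induction on $A\in\Phi$ that
\[
k\Vdash\theta A\quad\Longleftrightarrow\quad A\in\tau(k).
\]
For variables this is Step~2. For $\bot$, $\wedge$ and $\vee$ it is the
definition of a type. For an implication use~\eqref{eq:fit} and downward
induction on $k$. Finally, let $x=\st(k)$. Then $k\Vdash\Box\theta B$ means
that $B\in\tau(k')$ whenever $x\mathrel R\st(k')$. By (a) and the equality
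$\tau(k_z)=t_z$, this is equivalent to $B\in\pi_x$, and so to
$\Box B\in\tau(k)$.

Since $\varphi\notin t_r$, we obtain $k_r\nVdash\theta\varphi$.
\end{proof}

\subsection{From the states to arithmetic}\label{sec:arith}

In this subsection $T$ is a $\Sigma_1$-sound regular theory and $W$ is a
state tree. Add a new state $0$, with a strict edge from $0$ to $r$. The
model $\M$ is still taken over $W$.

\begin{lemma}[Solovay sentences]\label{lem:solovay}
There are arithmetical sentences $L_x$ and $\Sigma$-sentences $H_x$, for
$x\in W\cup\{0\}$, such that $L_0$ is true and $\PA$ proves:
\begin{enumerate}[label=\textup{(S\arabic*)},leftmargin=3em,itemsep=1pt]
\item exactly one $L_x$ holds, and
$H_x\leftrightarrow\bigvee_{z\ge x}L_z$;
\item $L_x\to\Box\bigvee_{z:\,xRz}H_z$, for $x\ne0$;
\item $L_x\to\neg\Box^c\neg L_z$, for $xRz$;
\item for every $S$, if $T^c\vdash S\to\neg L_{z'}$ then
$T^c\vdash S\to\neg L_z$, for $0\ne z\le z'$.
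\end{enumerate}
\end{lemma}

The proof is in the appendix. We write $\psi^H$ for the realization of
$\psi$ that sends $s_x$ to $H_x$. By (S1) and Lemma~\ref{lem:transfer}, $T$
proves $H_z\to H_x$ for $x\le z$, and $\neg(H_x\wedge H_z)$ for
incomparable $x$ and $z$.

\begin{lemma}[unprovability]\label{lem:lower}
Let a $\Box$-free formula $\psi$ fail at a node $k$ of $\M$. Then $\PA$
proves: for every $S$, if $T\vdash S\to\psi^H$, then
$T^c\vdash S\to\neg L_{\st(k)}$.
\end{lemma}

\begin{proof}
We use downward induction on $k$, for all $\psi$ at once. Let $z=\st(k)$,
and let $\Psi$ be the set of subformulas of $\psi$. Let $X$ be the
conjunction of the members of $\Psi$ forced at $k$. Let $\mathcal Y$
consist of
\begin{itemize}[itemsep=0pt]
\item the variables in $\Psi$ that are not forced at $k$, and
\item the formulas $X\to A$, where $A\in\Psi$ fails at some node $k'>k$.
\end{itemize}
Put $Z:=\bigvee\mathcal Y$. We omit the superscript $H$ and apply (G) with
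these $X$ and $Z$.

We claim that for $A\in\Psi$ the theory $T+H_z$ proves $A^\circ$ if
$k\Vdash A$, and proves $A^\circ\to Z$ otherwise. This goes by induction on
$A$. For a variable use $H_y^\circ\leftrightarrow H_y\vee Z$. The cases of
$\bot$, $\wedge$ and $\vee$ are immediate. Let $A$ be $B\to C$.

If $k\Vdash A$, then $[A]$ holds because $A$ is a conjunct of $X$. Also
$B^\circ\to C^\circ$ holds, since either $k\Vdash C$, or $k\nVdash B$ and
then $B^\circ$ implies $Z$ and hence $C^\circ$. If $k\nVdash A$, there are
two possibilities. If $k\Vdash B$ and $k\nVdash C$, then $A^\circ$ implies
$C^\circ$ and hence $Z$. Otherwise $A$ fails at some $k'>k$, so
$(X\to A)\in\mathcal Y$, and $A^\circ$ implies $[A]$ and hence $Z$. The
claim is proved.

Now argue in $\PA$, and let $T\vdash S\to\psi$. Then
$T\vdash S^\circ\to\psi^\circ$, so $T\vdash S\wedge H_z\to Z$ by the claim.
By (D) there are $\Sigma$-sentences $S_Y$, for $Y\in\mathcal Y$, such that
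$T\vdash S_Y\to Y$ and
\[
T^c\vdash S\wedge H_z\to\bigvee_YS_Y.
\]
If $Y=s_y$, then $y\not\le z$, so $T^c\vdash S_Y\to\neg L_z$ by (S1). If
$Y=(X\to A)$, then $Y$ fails at some $k'>k$, because $X$ is forced there.
The induction hypothesis gives $T^c\vdash S_Y\to\neg L_{\st(k')}$, and (S4)
gives $T^c\vdash S_Y\to\neg L_z$. Thus $T^c\vdash S\wedge H_z\to\neg L_z$.
Since $L_z$ implies $H_z$, we are done.
\end{proof}

\begin{lemma}[elimination of $\Box$]\label{lem:box}
Let $\psi$ be $\Box$-free. Let $O$ be the set of states $x\in W$ such that
$\psi$ is forced at all nodes $k$ of $\M$ with $x\mathrel R\st(k)$. Then
\[
T\vdash H_r\to\Bigl(\Box\psi^H\leftrightarrow\bigvee_{x\in O}H_x\Bigr).
\]
\end{lemma}

\begin{proof}
The set $O$ is upward closed. By (S1) and Lemma~\ref{lem:transfer}, it
suffices to prove in $\PA$ that $L_x\to\Box\psi^H$ for $x\in O$, and that
$L_x\to\neg\Box\psi^H$ for $x\in W\setminus O$.

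Let $x\in O$. The formula $\bigvee_{z:\,xRz}s_z\to\psi$ is forced
throughout $\M$. The components of $\M$ are exactly the finite Kripke
models of the following formulas: $s_r$; $s_z\to s_y$ for $y\le z$; and
$\neg(s_y\wedge s_z)$ for incomparable $y$, $z$. By the finite model
property, our formula follows from these in intuitionistic logic. Since
each $H_z$ implies $H_r$, we get $T\vdash\bigvee_{z:\,xRz}H_z\to\psi^H$.
Now apply (S2).

Let $x\notin O$, and take a node $k\nVdash\psi$ with $x\mathrel R\st(k)$.
By Lemma~\ref{lem:lower} with a true $S$, $\PA$ proves
$\Box\psi^H\to\Box^c\neg L_{\st(k)}$. Now apply (S3).
\end{proof}

\begin{proposition}\label{prop:arith}
Let $\psi$ be a modal formula in the variables $s_x$.
\begin{enumerate}[label=\textup{(\arabic*)},itemsep=1pt]
\item If $\psi$ fails at a node of $\M$, then it is not valid in $T$.
\item If $\psi$ fails at a node of $\M^*$, then it is not valid in $\HA^*$.
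\end{enumerate}
\end{proposition}

\begin{proof}
(1) By induction on $\psi$ we find a $\Box$-free formula $\psi_0$, forced
at the same nodes, such that
$T\vdash H_r\to(\psi^H\leftrightarrow\psi_0^H)$. Only the case $\Box\chi$
needs attention. By co-reflection for $H_r$, the induction hypothesis gives
$T\vdash H_r\to(\Box\chi^H\leftrightarrow\Box\chi_0^H)$. Then
Lemma~\ref{lem:box} replaces $\Box\chi_0$ by $\bigvee_{x\in O}s_x$, which
is forced at the same nodes.

Suppose that $k\nVdash\psi$ and $T\vdash\psi^H$. Then
$T\vdash H_r\to\psi_0^H$. Lemma~\ref{lem:lower} gives
$T^c\vdash H_r\to\neg L_{\st(k)}$, and hence $T^c\vdash\neg L_{\st(k)}$.
This contradicts (S3), because $L_0$ is true.

(2) Take $T=\HA$. Obtain $\psi'$ from $\psi$ by replacing, from the inside
out, each implication $\chi$ by $\chi\wedge\Box\chi$. By induction, a node
forces $\psi$ in $\M^*$ if and only if it forces $\psi'$ in $\M$. Let
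$\sigma$ be the realization in $\HA^*$ that sends $s_x$ to $H_x$. The
translation $g$ fixes $\Sigma$-sentences, so $(\psi^\sigma)^g$ is the
realization $(\psi')^H$ in $\HA$. By the proof of (1), $\HA$ does not prove
it. Hence $\HA^*\nvdash\psi^\sigma$.
\end{proof}

\subsection{Completeness and decidability}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Consider $\C$ with a $\Sigma_1$-sound regular theory $T$, or $\C^*$ with
$T=\HA^*$. For a formula $\varphi$, each of the following statements
implies the next one, and the last implies the first.
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item $\varphi$ is not a theorem of the calculus.
\item $\varphi$ is refuted by a chart within the bounds of
Proposition~\ref{prop:chart}.
\item Some substitution instance of $\varphi$ fails in $\M$ (in $\M^*$)
over some state tree.
\item $\varphi$ is not valid in $T$.
\end{enumerate}
The implications are Propositions~\ref{prop:chart}, \ref{prop:subst}
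and~\ref{prop:arith}, and Theorem~\ref{th:sound}. For the third one, note
that a realization of $\theta\varphi$ is a realization of $\varphi$.
Together with Proposition~\ref{prop:reg} this proves (1) and (2).

A chart as in (ii) has size $2^{O(N^2\log N)}$, so it can be guessed in
exponential time. Conditions (a) and (c) are checked directly. In (b) there
are at most $2^N$ different intersections for each state. They are
generated from $o_x$ by intersecting with one type at a time. Hence the set
of non-theorems belongs to $\mathrm{NEXPTIME}$.
\end{proof}

\begin{remark}[which sentences are needed]
The refuting realizations are propositional combinations of
$\Sigma$-sentences. Thus the provability logics of $\HAS$ and $\IZF$ do not
change if only arithmetical sentences may be substituted for the variables.
(End of remark.)
\end{remark}

\section{Comparison with related results}\label{sec:comp}

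\emph{The calculi.} The axioms and rules of $\C$ are instances of Visser's
principles of preservativity for $\HA$, studied by
Iemhoff~\cite{Vis02,Iem03}. Mojtahedi~\cite{Moj22} was the first to show
that principles of this kind give the whole provability logic of $\HA$. By
Theorem~\ref{th:main}, the theorems of $\C$ are exactly those of his logic.
The reduction of arbitrary realizations to combinations of
$\Sigma_1$-sentences is due to Ardeshir and Mojtahedi~\cite{AM15}, and is
central in~\cite{Moj22}.

\emph{The theory $\HA^*$.} De Jongh and Visser~\cite{dJV96} proved that the
propositional rules admissible in $\HA^*$ are just the derivable ones. So
(A3) is not valid in $\HA^*$, and its provability logic is not the sum of
$\iSL$ and the logic of $\HA$. Theorem~\ref{th:main}(2) shows that the
additional premise $\Box X$ is the only correction needed. The passage from
$\HA^*$ to $\HA$ in Proposition~\ref{prop:arith}(2) follows~\cite{AM19}.

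\emph{The tools.} The translation in (G) combines de Jongh's translation
(see~\cite{Vis02}) with Friedman's~\cite{Fri78}. Its semantic ancestor is
Smory\'nski's addition of a root to Kripke models~\cite{Smo73}, and the
algebra used in the appendix is an Artin gluing. For the Kripke-model
approach to the logic of constructive set theories see~\cite{IP22}.
Lemma~\ref{lem:root} adapts Iemhoff's construction of tight
predecessors~\cite{Iem01}. Proposition~\ref{prop:subst} is an analogue of
Ghilardi's theorem that the extension property yields a
unifier~\cite{Ghi99}, and its formulas are modelled on those of de Jongh.
The function behind Lemma~\ref{lem:solovay} is a simple form of the one
used by Berarducci~\cite{Ber90} and Shavrukov~\cite{Sha88}. For $T=\HA$,
Proposition~\ref{prop:arith}(1) is close to the completeness theorem
of~\cite{AM18}.

\section{Open questions}\label{sec:open}

\begin{enumerate}[leftmargin=1.8em,itemsep=3pt]
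\item \textbf{Predicative set theory.} Is the provability logic of
$\mathrm{CZF}$ also given by $\C$? Our proof of (G) forms the truth values
of arbitrary sentences, which requires full Separation.
\item \textbf{Weak arithmetic.} Lemma~\ref{lem:solovay} uses reflection for
finite fragments. Does Theorem~\ref{th:main}(1) extend to finitely
axiomatized fragments of $\HA$?
\item \textbf{The complexity of $\C^*$.} Is the upper bound of
Theorem~\ref{th:main}(3) exact for $\HA^*$?
\end{enumerate}

\appendix

\section{Deferred proofs}

\begin{proof}[Proof of property \textup{(G)} in Proposition~\ref{prop:reg}]
Fix $X$ and $Z$ and argue in $T$. Put $j(u):=(X\to u)\vee Z$. This
operation is monotone and preserves binary conjunctions. Let $\HH$ consist
of the pairs $(u,v)$ of truth values such that
\[
u\to X,\qquad Z\to v,\qquad v\to j(u),
\]
ordered componentwise. Its top is $(X,\top)$, its bottom is $(\bot,Z)$, and
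binary meets are componentwise. It is a complete Heyting algebra with the
operations
\begin{align*}
\textstyle\bigvee_i(u_i,v_i)&=
\bigl(\exists i\,u_i,\ Z\vee\exists i\,v_i\bigr),\\
\textstyle\bigwedge_i(u_i,v_i)&=
\bigl(X\wedge\forall i\,u_i,\ \forall i\,v_i\wedge j(\forall i\,u_i)\bigr),\\
(u,v)\Rightarrow(u',v')&=
\bigl(X\wedge(u\to u'),\ (v\to v')\wedge j(u\to u')\bigr).
\end{align*}
Indeed, these pairs lie in $\HH$. The conjuncts with $j$ do not affect the
universal properties, because the second component of any element of $\HH$
implies $j$ of the first. In $\IZF$ the truth values are the subsets of
$\{0\}$, the sentences $X$ and $Z$ define such subsets by Separation, and
$\HH$ is a set. In $\HA$ and $\HAS$ an element of $\HH$ is a pair of
formulas, and only definable families occur.

We give each formula $A$ a value $(u_A,v_A)$, interpreting the connectives
and quantifiers by these operations, so that $T$ proves:
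\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item $(u_A,v_A)$ is the top, for each theorem $A$ of $T$;
\item $X\to(u_A\leftrightarrow A)$, for each sentence $A$;
\item $(u_S,v_S)=(X\wedge S,\ Z\vee S)$, for each $\Sigma$-sentence $S$.
\end{enumerate}
All clauses of (G) then hold for $A^\circ:=v_A$, since (ii) makes $j(u_A)$
equivalent to $[A]$. The axioms and rules of logic are sound for any
Heyting-valued interpretation. Note also that, under the assumption $X$,
the first projection preserves $\Rightarrow$ and all joins and meets.

\emph{The theory $\HA$.} The quantifiers range over the numbers. An
equation has the top or the bottom value according as it is true or false.
This gives (ii), (iii) and the quantifier-free axioms. For the induction
axiom, prove by induction on $n$ that the value of its premise is below the
value of $A(n)$.

\emph{The theory $\HAS$.} In addition, the set variables range over the
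functions from numbers to $\HH$, represented by pairs of sets.
Comprehension holds because the value of $A(n)$ is such a function of $n$,
by comprehension in $\HAS$. Under the assumption $X$, every set is the
first component of such a function. This gives (ii).

\emph{The theory $\IZF$.} Use the Heyting-valued universe $V^{\HH}$. The
theory $\IZF$ proves that, for every complete Heyting algebra, each of its
axioms has the top value in this universe~\cite{Gra79}. This gives (i). The
natural numbers of $V^{\HH}$ are given by the standard name $\check\omega$,
with the standard primitive recursive functions. This gives (iii). For
(ii), assume $X$ and define by recursion on names
\[
\kappa(a):=\{\kappa(b):b\in\operatorname{dom}a\text{ and the first
component of $a(b)$ holds}\}.
\]
The map $\kappa$ is onto the universe, since $\kappa(\check x)=x$. The
first component of the value of $A(\vec a)$ holds if and only if
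$A(\kappa\vec a)$. For atomic $A$ this follows by induction on names, and
for other formulas from the properties of the first projection.

In each case the required derivations are built by primitive recursion on
formulas and derivations, so the construction is verifiable.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:solovay}]
We make the usual conventions on coding. A $T^c$-proof with number $n$ has
a unique conclusion and lies in $T^c_n$. A theorem of $T^c_m$ has
arbitrarily large proofs in $T^c_m$.

By the recursion theorem define a primitive recursive function $h$ whose
values are pairs of a state and a number. Let $L_z$ say that the state is
eventually $z$, and let $H_x$ say that the state is $\ge x$ at some step.
Put $h(0):=(0,0)$. If $h(n)=(x,d)$, then $h(n+1)$ is given by the first
applicable clause:
\begin{enumerate}[label=(\arabic*),itemsep=0pt]
\item $(z,n)$, if $n$ is a $T^c$-proof of $\neg L_z$ and $xRz$;
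\item $(z,d)$, if $n$ is a $T^c_d$-proof of $\neg L_z$ and $x<z$;
\item $(x,d)$ otherwise.
\end{enumerate}
Argue in $\PA$. The state climbs in a finite tree, and the number changes
only when the state does. So $h$ is eventually constant, which gives (S1).
By induction on $n$,
\begin{equation}\label{eq:inv}
\text{if $h(n)=(z,d)$ and $z\ne0$, then $T^c_d\vdash\neg L_z$.}
\end{equation}

(S3) If $L_x$ holds and $\neg L_z$ is provable, where $xRz$, then a large
proof of $\neg L_z$ moves $h$ away from $x$. This is impossible.

(S2) Let $L_x$ hold with $x\ne0$, and let $h(n)=(x,d)$. Then $T^c$ proves
this equation. Inside $T^c$, let $(z,e)$ be the limit of $h$.
By~\eqref{eq:inv}, $\neg L_z$ is provable in $T^c_e$. Since $L_z$ holds,
reflection for $T^c_d$ gives $e\ne d$. So clause (1) was applied at step
$n$ or later, and therefore $xRz$. Thus
$T^c\vdash\bigvee_{z:\,xRz}H_z$. By Lemma~\ref{lem:transfer}, $T$ proves
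this sentence too.

(S4) We may assume $z<z'$. Let $T^c\vdash S\to\neg L_{z'}$. By formalized
$\Sigma_1$-completeness, $T^c\vdash S\to\Box^c_m\neg L_{z'}$ for a large
enough $m$. Inside $T^c$, assume $S$ and $L_z$, and let $(z,e)$ be the
limit of $h$. By~\eqref{eq:inv} and reflection for $T^c_m$, we have $e>m$.
Hence $\neg L_{z'}$ has arbitrarily large proofs in $T^c_e$, and one of
them moves $h$ away from $z$. This contradiction shows that
$T^c\vdash S\to\neg L_z$.

Finally, suppose that $L_z$ is true for some $z\ne0$. Then
$T^c\vdash\neg L_z$ by~\eqref{eq:inv}, although all theorems of $T^c$ are
true by Lemma~\ref{lem:transfer}. Hence $L_0$ is true.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM15} M.~Ardeshir, M.~Mojtahedi. Reduction of provability logics
to $\Sigma_1$-provability logics. \emph{Logic Journal of the IGPL}
23(5):842--847, 2015.

\bibitem{AM18} M.~Ardeshir, M.~Mojtahedi. The $\Sigma_1$-provability logic
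of $\HA$. \emph{Annals of Pure and Applied Logic} 169(10):997--1043, 2018.

\bibitem{AM19} M.~Ardeshir, M.~Mojtahedi. The $\Sigma_1$-provability logic
of $\HA^*$. \emph{Journal of Symbolic Logic} 84(3):1118--1135, 2019.

\bibitem{Ber90} A.~Berarducci. The interpretability logic of Peano
arithmetic. \emph{Journal of Symbolic Logic} 55:1059--1089, 1990.

\bibitem{dJV96} D.~de Jongh, A.~Visser. Embeddings of Heyting algebras. In:
\emph{Logic: from Foundations to Applications}, 187--213, Oxford University
Press, 1996.

\bibitem{Fri78} H.~Friedman. Classically and intuitionistically provably
recursive functions. In: \emph{Higher Set Theory}, Lecture Notes in
Mathematics 669, 21--27, Springer, 1978.

\bibitem{Ghi99} S.~Ghilardi. Unification in intuitionistic logic.
\emph{Journal of Symbolic Logic} 64(2):859--880, 1999.

\bibitem{Gra79} R.\,J.~Grayson. Heyting-valued models for intuitionistic
set theory. In: \emph{Applications of Sheaves}, Lecture Notes in
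Mathematics 753, 402--414, Springer, 1979.

\bibitem{HP93} P.~H\'ajek, P.~Pudl\'ak. \emph{Metamathematics of
First-Order Arithmetic.} Springer, 1993.

\bibitem{Iem01} R.~Iemhoff. On the admissible rules of intuitionistic
propositional logic. \emph{Journal of Symbolic Logic} 66(1):281--294, 2001.

\bibitem{Iem03} R.~Iemhoff. Preservativity logic: an analogue of
interpretability logic for constructive theories. \emph{Mathematical Logic
Quarterly} 49(3):230--249, 2003.

\bibitem{IP22} R.~Iemhoff, R.~Passmann. Logics and admissible rules of
constructive set theories. arXiv:2212.03105, 2022.

\bibitem{Moj22} M.~Mojtahedi. On the provability logic of $\HA$.
arXiv:2206.00445, 2022.

\bibitem{OV26} A.~Onoprienko, N.~Vereshchagin. Arithmetical and
set-theoretic semantics of the logic of problems and propositions.
arXiv:2611.18300, 2026.

\bibitem{Rat08} M.~Rathjen. Metamathematical properties of intuitionistic
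set theories with choice principles. In: \emph{New Computational
Paradigms}, 287--312, Springer, 2008.

\bibitem{Sha88} V.\,Yu.~Shavrukov. The logic of relative interpretability
over Peano arithmetic. Preprint, Steklov Mathematical Institute, Moscow,
1988.

\bibitem{Smo73} C.~Smory\'nski. Applications of Kripke models. In:
\emph{Metamathematical Investigation of Intuitionistic Arithmetic and
Analysis}, Lecture Notes in Mathematics 344, 324--391, Springer, 1973.

\bibitem{Sol76} R.\,M.~Solovay. Provability interpretations of modal logic.
\emph{Israel Journal of Mathematics} 25(3--4):287--304, 1976.

\bibitem{Tro98} A.\,S.~Troelstra. Realizability. In: \emph{Handbook of
Proof Theory}, 407--473, Elsevier, 1998.

\bibitem{Vis82} A.~Visser. On the completeness principle: a study of
provability in Heyting's arithmetic and extensions. \emph{Annals of
Mathematical Logic} 22(3):263--295, 1982.

\bibitem{Vis02} A.~Visser. Substitutions of $\Sigma^0_1$-sentences:
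explorations between intuitionistic propositional logic and intuitionistic
arithmetic. \emph{Annals of Pure and Applied Logic} 114:227--271, 2002.

\bibitem{VL24} A.~Visser, T.~Litak. Lewis and Brouwer meet strong L\"ob.
arXiv:2404.11969, 2024.

\end{thebibliography}
\end{document}
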